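\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
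\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\title{Local decomposability and endoscopy for Hida families on $\mathrm{U}(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the theorem of Ghate and Vatsal for unitary groups in three variables over an imaginary quadratic field in which the odd prime $p$ splits. A Hida family with non-trivial monodromy at one split prime $\ell\neq p$ is endoscopic if and only if its Galois representation is decomposable at $p$, and if and only if its de Rham specializations are dense in each of two singular weights. Nothing is assumed about the residual representation or about any Selmer group. The proof uses a classicality theorem for Picard modular forms of weight two to show that a Frobenius eigenvalue at $\ell$ is constant along a curve in the family. It then passes from $p$-adic to $\ell$-adic Hida theory.
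\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Greenberg and Coleman asked whether an ordinary newform of weight at least two must have complex multiplication when its $p$-adic Galois representation splits at $p$. The question is open. For families, it has the following answer.

\begin{theorem*}[Ghate--Vatsal \cite{GV}]
Let $p$ be odd. Let $F$ be a Hida family whose residual representation is $p$-distinguished and is absolutely irreducible over the quadratic subfield of $\Q(\zeta_p)$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $F$ has complex multiplication.
\item Infinitely many weight one specializations of $F$ are classical.
\item The Galois representation of $F$ is decomposable at $p$.
\end{enumerate}
\end{theorem*}

One expects that, for every group, a family which decomposes at $p$ is a lift from a smaller group. The proof in \cite{GV} does not extend, for two reasons. It needs Buzzard's classicality theorem in weight one \cite{Bu}, with arbitrary ramification at $p$. More seriously, it needs weight one forms to have finite Galois image. In higher rank, the singular weights that occur in coherent cohomology give Galois representations with infinite image.

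Castella and Wang-Erickson \cite{CWE1,CWE2} found another approach, through Ribet's method. Deo and Palvannan \cite{DP} carried it to $\mathrm{GSp}_4$. They characterize families of stable Yoshida lifts by decomposability at $p$, and by the density of de Rham points of singular weight. Their characterizations assume that certain Selmer groups are pseudo-null and cyclic, and they require a list of conditions on the residual representation.

In this article we obtain both kinds of characterization for $\mathrm{U}(3)$, with no hypothesis of either sort. The lifts are now the endoscopic families. Our one hypothesis is that the family has non-trivial monodromy at some split prime $\ell\neq p$. We do not remove the hypotheses of \cite{DP} for $\mathrm{GSp}_4$; Section \ref{sec:limits} explains why.

The argument has three steps. Suppose that a non-endoscopic family has a local summand $\chi$ of rank one. Consider a curve in the family on which the other summand has Hodge--Tate weights $\{0,1\}$, while the weight of $\chi$ varies.
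\begin{enumerate}
\item The curve passes through two singular weights, where $\chi$ has weight $0$ or $1$. We show that each of them carries infinitely many classical Picard modular forms.
\item In these weights the Hodge polygon leaves only one possible position for the slopes of a Steinberg block at $\ell$. By Kronecker's theorem, the Frobenius eigenvalue of the block is then a fixed algebraic number times a root of unity. Since this holds in \emph{both} weights, the eigenvalue is constant on the curve.
\item All regular classical points of the curve are therefore ordinary at $\ell$, and so are their Galois conjugates. Traces of Hecke operators on the resulting $\ell$-adic families are measures with discrete values and bounded Fourier transform. Such measures have finite support, and this forces reducibility.
\end{enumerate}

Several of these ideas have precedents. Pan \cite{Pa} deduced classicality in weight one from the semisimplicity of the Sen operator, and Boxer--Calegari--Gee--Pilloni \cite{BCGP} did so for Siegel forms of weight two. We use the same geometric Sen theory, in the form due to Rodr\'iguez Camargo \cite{RC1,RC2}, and obtain the classical form from an explicit formula. Combining Galois conjugation with the rigidity of power series goes back to Hida \cite{H3}, and Stubley \cite{St} used it to reprove the equivalence of (i) and (ii) above. The main new points are the use of two singular weights in step (2) and the change of prime in step (3).

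\subsection{Setting: Hida families on $\mathrm{U}(3)$}
Let $E\subset\C$ be an imaginary quadratic field of class number $h$, and let $p$ be an odd prime that splits in $E$. Fix an isomorphism $\overline{\Q}_p\cong\C$. It determines a place $\p\mid p$ of $E$, with decomposition group $G_\p$. Frobenius elements are geometric, and local class field theory sends uniformizers to them. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. Let $H$ be a definite unitary group in three variables for $E/\Q$, and put $\Lambda=\Z_p[[(1+p\Z_p)^3]]$.

A \emph{Hida family} is a $\Lambda$-algebra map from the ordinary Hecke algebra of $H$, of any tame level, to a domain $\II$ that is finite and torsion-free over $\Lambda$. We enlarge $\II$ freely. The family gives a semisimple three-dimensional representation $\rho$ of $G_E$ over an algebraic closure of $\mathrm{Frac}(\II)$. It also gives an ordered triple of characters $\psi_i:G_\p\to\II^\times$ with
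\[(\rho|_{G_\p})^{\mathrm{ss}}=\psi_1\oplus\psi_2\oplus\psi_3 .\]
We denote the family by $(\rho;\psi_1,\psi_2,\psi_3)$, and call it \emph{endoscopic} if $\rho$ is reducible. By \cite{Ro,BR}, this means that its generic classical members are lifts from $\mathrm{U}(2)\times\mathrm{U}(1)$.

A \emph{point} is a continuous homomorphism $x:\II\to\overline{\Q}_p$, and $\rho_x$ is the semisimple specialization at $x$. The point has \emph{weight} $(h_1,h_2,h_3)\in\Z^3$ if each $\psi_{i,x}\epsilon^{h_i}$ has finite order on inertia. It is \emph{regular} if $h_1<h_2<h_3$. A \emph{line} is an irreducible component $\Spec\JJ$ of the locus in $\Spec\II$ where $\psi_1^n$ and $(\psi_2\epsilon)^n$ are unramified, for some $n\geq1$. Thus the first two weights are $(0,1)$ on a line, and $\JJ$ is finite and torsion-free over the Iwasawa algebra of the third variable. The union of all lines is Zariski dense.

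\begin{setup}\label{setup}
There is a place $w$ of $E$, above a split prime $\ell\neq p$, whose inertia group has infinite image under $\rho$.
\end{setup}

This holds as soon as one classical member of the family has non-trivial monodromy at $w$.

\subsection{Main results}
We begin with classicality. A Picard modular form of weight two is a holomorphic form on $\mathrm{U}(2,1)$ whose expected Hodge--Tate weights are $(0,1,1)$; see Section \ref{sec:picard}.

\begin{Theorem}\label{thm:classical}
Let $\Spec\JJ$ be a line in a Hida family, and suppose that its Galois representation is absolutely irreducible. Consider the points $x$ of $\JJ$ of weight $(0,1,1)$ for which $\rho_x|_{G_\p}$ is Hodge--Tate. All but finitely many of them are, up to conjugation over $\Q_p$, eigensystems of ordinary Picard cusp forms of weight two. The tame level of these forms depends only on that of the family.
\end{Theorem}

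The second theorem replaces the finiteness of Artin images. Refinements are defined in Section \ref{sec:definite}, and $r_\pi$ denotes the $p$-adic Galois representation of $\pi$.

\begin{Theorem}\label{thm:finite}
Let $w$ be a place above a split prime $\ell$. Fix a compact open subgroup $K\subset H(\A_f)$, an integer $N\geq1$, and $\theta_1,\theta_2\in E$ that are units at $w$. Only finitely many automorphic representations $\pi$ of $H$ satisfy all of the following.
\begin{enumerate}[label=(\roman*)]
\item $\pi^K\neq0$, and $\pi$ has weight $(0,1,m)$ for some $m\geq2$.
\item $\pi_w$ has a refinement $(\beta_1,\beta_2,\beta_3)$ with $\beta_1(\ell)^N=\theta_1$ and $(\beta_2(\ell)/\ell)^N=\theta_2$.
\item $r_\pi$ is irreducible.
\end{enumerate}
\end{Theorem}

Our main result is the following.

\begin{Theorem}\label{thm:main}
For a Hida family as in Set-up \ref{setup}, the following are equivalent.
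\begin{enumerate}[label=(\alph*)]
\item\label{it:end} The family is endoscopic.
\item\label{it:dR} For each of the multisets $\{0,0,1\}$ and $\{0,1,1\}$, the points $x$ at which $\rho_x|_{G_\p}$ is de Rham with those Hodge--Tate weights are Zariski dense in $\Spec\II$.
\item\label{it:dec} The representation $\rho|_{G_\p}$ is decomposable.
\end{enumerate}
\end{Theorem}

This answers the analogue of the question of Greenberg and Coleman in almost all weights.

\begin{Corollary}\label{cor}
Fix a compact open subgroup $K\subset H(\A_f)$. Outside a set of weights of density zero, the following holds. Let $\pi$ be an ordinary automorphic representation of level $K$. Suppose that $r_\pi$ is irreducible and has infinite inertial image at a split place not dividing $p$. Then $r_\pi|_{G_\p}$ is indecomposable.
\end{Corollary}

\begin{remark}
The residual representation may be reducible, or even trivial. In particular, Theorem \ref{thm:main} applies to non-endoscopic families that are congruent to endoscopic ones. This is the situation in which \cite{CWE1,DP} need their hypotheses on class groups and Selmer groups.
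\end{remark}

\section{Automorphic forms on the definite unitary group}\label{sec:definite}

\subsection{Galois representations and refinements}
An automorphic representation $\pi$ of $H$ has a semisimple Galois representation $r_\pi:G_E\to\GL_3(\overline{\Q}_p)$ with $r_\pi^c\cong r_\pi^\vee\epsilon^{-2}$. The \emph{weight} of $\pi$ is the triple $h_1<h_2<h_3$ of Hodge--Tate weights at $\p$.

For a place $v$ above a split prime $q$, we identify $H(\Q_q)$ with $\GL_3(E_v)=\GL_3(\Q_q)$ and write $\pi_v$ for the local component. If $r_\pi$ is irreducible, then the base change of $\pi$ is cuspidal \cite{Ro}. In that case $\pi_v$ is tempered, and for $v\nmid p$ the Frobenius semisimple Weil--Deligne representation of $r_\pi$ at $v$ corresponds to $\pi_v\otimes|\det|^{-1}$ \cite{Ca}.

A \emph{refinement} of $\pi_v$ is a triple $(\beta_1,\beta_2,\beta_3)$ of smooth characters of $\Q_q^\times$ such that $\bigotimes_i\beta_i|\cdot|$ occurs in the normalized Jacquet module for the upper triangular Borel subgroup. For a diagonal matrix $t=\diag(t_1,t_2,t_3)$ with non-increasing valuations, let $U_t$ be the usual double coset operator on vectors fixed by the integral upper unipotent matrices. Refinements correspond to simultaneous eigenvectors of the $U_t$ with non-zero eigenvalues. The eigenvalues of $U_{\diag(q,1,1)}$ and $U_{\diag(q,q,1)}$ are
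\begin{equation}\label{eq:U}
\beta_1(q)\qquad\text{and}\qquad \beta_1(q)\beta_2(q)/q .
\end{equation}
A refinement at $\p$ is \emph{ordinary} if $\val_p\beta_i(p)=h_i$ for all $i$. It then defines characters of $G_\p$ by
\begin{equation}\label{eq:psi}
\psi_i(t)=\beta_i(t)\,t^{-h_i},\qquad t\in\Q_p^\times .
\end{equation}

\subsection{Hida theory}
We use the following facts from \cite[\S2]{Ge}. The ordinary Hecke algebra $\TT(K^p)$ is finite and torsion-free over $\Lambda$. It carries a pseudo-representation of $G_E$ and characters $\psi_1,\psi_2,\psi_3$, whose values generate it topologically. Its regular points are exactly the systems $(r_\pi;\psi_1,\psi_2,\psi_3)$ given by \eqref{eq:psi}, for ordinary refinements of representations $\pi$ of tame level $K^p$.

\begin{lemma}\label{lem:glue}
Let a pseudo-representation and three characters with values in $\II$ be given, with $\II$ finite and torsion-free over $\Lambda$ through these characters. If their specializations at a Zariski dense set of points are points of $\TT(K^p)$, then they form a Hida family.
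\end{lemma}

\begin{proof}
The map from $\TT(K^p)$ to the product of the residue fields of these points sends topological generators into the compact subring $\II$.
\end{proof}

Fix an algebraic Hecke character $\nu$ of $E$ with Hodge--Tate weights $1$ at $\p$ and $0$ at $\bar\p$, unramified above $p$ and $\ell$. Put $\xi=\nu^c/\nu$. Applying the lemma to twists of contragredients, we see that each Hida family has a \emph{dual family}
\begin{equation}\label{eq:dual}
\rho^\dagger=\rho^\vee\epsilon^{-2}\xi,\qquad \psi_i^\dagger=\psi_{4-i}^{-1}\epsilon^{-2}\xi .
\end{equation}
Duality is an involution. It sends the weight $(h_1,h_2,h_3)$ to $(1-h_3,1-h_2,1-h_1)$.

\subsection{Shapes of the Galois representations}\label{sec:omega}
The representation $\rho$ stabilizes a finitely generated $\II$-lattice. So we may fix a non-empty open set $\Omega\subset\Spec\II[1/p]$ with the following properties.
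\begin{itemize}
\item The constituents of $\rho$ are realized on free modules over $\Omega$, with absolutely irreducible fibres.
\item For $x\in\Omega$ and $i\neq j$, the character $\psi_{i,x}/\psi_{j,x}$ differs on inertia from $1$ and $\epsilon^{\pm1}$.
\item The modules $\Hom_{G_\p}(\psi_i,\rho)$ and $\Hom_{G_\p}(\rho,\psi_i)$ are free over $\Omega$ and commute with specialization.
\end{itemize}
A character of multiplicity one is a direct summand exactly when it is both a subrepresentation and a quotient. Hence, for $x\in\Omega$, the character $\psi_{i,x}$ is a summand of $\rho_x|_{G_\p}$ if and only if $\psi_i$ is a summand of $\rho|_{G_\p}$.

Now suppose that $\rho$ is irreducible and that Set-up \ref{setup} holds. By Grothendieck's monodromy theorem, $\rho$ has a Weil--Deligne representation at $w$, whose monodromy operator has rank one or two. Its semisimplification is the sum of three $\II$-valued characters
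\begin{equation}\label{eq:ref}
(\alpha,\ \alpha|\cdot|^{-1},\ \beta).
\end{equation}
In rank one the first two characters form the Steinberg block. In rank two we have $\beta=\alpha|\cdot|^{-2}$. Put $a=\alpha(\ell)$ and $b=\beta(\ell)$.

Shrink $\Omega$ so that the rank is constant on it. By local-global compatibility, \eqref{eq:ref} then specializes to a refinement of $\pi_w$ at each regular point of $\Omega$. In rank one, temperedness gives $|b/a|=\ell^{1/2}$ at these points. So in that case we may also assume that
\begin{equation}\label{eq:unlinked}
x(b/a)\notin\{\ell^{-1},1,\ell,\ell^2\}\qquad\text{for all }x\in\Omega .
\end{equation}

\section{Picard modular forms}\label{sec:picard}

\subsection{Picard modular surfaces}
Let $G=\mathrm{GU}(2,1)$, and let $G^1$ be its unitary subgroup. We identify $G^1(\A_f)$ with $H(\A_f)$. For neat $K$, let $X_K$ be the Picard modular surface over $E$, with universal abelian threefold $A$. We normalize so that $\OO_E$ acts through the structure map on a summand $\EE\subset\Lie A$ of rank one. Put
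\[\LL_n=\Omega^2_{X_K}\otimes\EE^{\otimes n}.\]
Sections of $\LL_n$ are Picard modular forms of weight $3-n$. We only need $n\in\{0,1\}$, and we attach to $\LL_n$ the triple $(h_1,h_2,h_3)=(0,1,2-n)$.

Let $\Pi$ be an automorphic representation of $G$. Its Hecke eigensystem and its refinements at a split place will mean those of the \emph{contragredient} of its restriction to $G^1$. We write $G(\Q_p)=E_{\bar\p}^\times\times\GL_3(\Q_p)$. All levels contain $\OO_{E_{\bar\p}}^\times$, and we omit this factor and the tame level from the notation.

\begin{theorem}[\cite{Ro,LR}]\label{thm:rog}
\leavevmode
\begin{enumerate}
\item Representations with cuspidal base change transfer in both directions, with the same finite part, between $H$ and the discrete series of $G^1$ of the same weight.
\item Let $\pi$ have weight $(0,1,2)$, with $r_\pi$ irreducible. Let $\omega$ be a Hecke character of $E$ of finite order that extends the central character of $\pi^\vee$. Then the extension of $\pi_f^\vee$ to $G(\A_f)$ by $\omega$ occurs in $\varinjlim_K H^2(X_{K,\overline{\Q}},\overline{\Q}_p)$. Every $G_E$-constituent of the corresponding Hecke eigenspace is $r_\pi\otimes\eta$. Here $\eta$ is the Galois character attached to $(\omega^c)^{-1}$.
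\end{enumerate}
\end{theorem}

One can choose $\omega$ unramified at $\bar\p$, with conductor away from $p$ bounded in terms of the tame level of $\pi$. Then $\eta$ is unramified at $\p$.

\subsection{The Igusa tower}
Let $C=\C_p$. Let $X_K^\circ\subset X_{K,C}^{\mathrm{an}}$ be the locus of good reduction, which is quasi-compact. By the rigid Koecher principle (see \cite{BPS}), functions and sections of $\LL_n$ on $X_K^\circ$ extend to the minimal compactification and are algebraic. In particular, $X_K^\circ$ and $X_{K,C}$ have the same connected components.

The group $\mathcal{G}=A[\p^\infty]$ has dimension one and height three. Let $X_\infty$ be the perfectoid tower over $X^\circ$ that classifies bases $e_1,e_2,e_3$ of $T_p\mathcal{G}$. On it we have the Hodge--Tate sequence
\[0\to\EE(1)\to\OO^3\to\omega_{\mathcal{G}^\vee}\to0 .\]
The Kodaira--Spencer isomorphism $\Omega^1\cong\EE^{-1}\otimes\omega_{\mathcal{G}^\vee}$ gives
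\begin{equation}\label{eq:KS}
\LL_1\cong\EE(1)^{-2}\otimes\det(\OO^3)(1),
\end{equation}
equivariantly for $\GL_3(\Z_p)$ and for the Galois group.

Let $Z\subset X_\infty$ be the locus of ordinary reduction where $e_1$ spans the Tate module of the multiplicative part. On $Z$, the vector $e_1$ generates $\EE(1)$. Let $P\subset\GL_3$ be the stabilizer of the line through $e_1$. The ordinary locus is dense in the special fibre, and $\det$ maps $P(\Z_p)$ onto $\Z_p^\times$. Hence $Z$ meets every connected component at every finite level. In particular, classical forms restrict injectively to $Z$.

Fix $r\geq1$. Let $P_r\subset P(\Z_p)$ consist of the matrices that are upper unipotent modulo $p^r$. Let $P_r^1$ be the kernel of the upper left entry $P_r\to\Gamma:=1+p^r\Z_p$. Write $K(p^n)$ for the principal congruence subgroup, and put $K_n=P_r^1K(p^n)$ for $n\geq r$.

The image $\Ig_n$ of $Z$ in $X_{K_n}^\circ$ is the generic fibre of a smooth formal scheme, finite \'etale over the ordinary locus. Let $\VV$ be the $p$-adic completion of $\varinjlim_nH^0(\Ig_n,\Omega^2)$. This is a space of $p$-adic modular forms, and the operators $U_t$ preserve its unit ball \cite{H2}. Division by $e_1^n$ embeds the sections of $\LL_n$ into $\VV$. Under this embedding,
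\begin{equation}\label{eq:norm}
U_t\ \text{on }\VV\quad\text{restricts to}\quad t_1^{-n}U_t\ \text{on sections of }\LL_n .
\end{equation}
These constructions work at every split place.

\begin{theorem}[Hida]\label{thm:hida}
Let $\Pi$ be an irreducible representation generated by a Picard cusp form of weight two. Let $(\beta_1,\beta_2,\beta_3)$ be a refinement of $\Pi$ at a place $v$ above a split prime $q$.
\begin{enumerate}
\item\label{it:slopes} The $\beta_i(q)$ are algebraic. For each valuation of $\overline{\Q}$ above $v$ with $\val(q)=1$,
\[\val\beta_1(q)\geq0,\qquad \val\beta_1\beta_2(q)\geq1,\qquad \val\beta_1\beta_2\beta_3(q)=2 .\]
\item\label{it:family} Suppose that $v=\p$, that the refinement is ordinary, and that the eigensystem of $\Pi$ is that of an irreducible Galois representation $\varrho$. Define $\psi_i$ by \eqref{eq:psi}. Then $(\varrho;\psi_1,\psi_2,\psi_3)$ is a point of $\TT(K^p)$, where $K^p$ depends only on the tame level of $\Pi$.
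\end{enumerate}
\end{theorem}

\begin{proof}
The forms and the Hecke operators are defined over $E$, which gives algebraicity. The inequalities say that the operators \eqref{eq:norm} have integral eigenvalues. The equality holds because the central operators are isometries.

For (2), the ordinary Hecke algebra on cuspidal $p$-adic modular forms for $G$ is finite and torsion-free over $\Lambda$, and its points of sufficiently regular weight are classical \cite{H2,Hs}. Take an irreducible component through $\Pi$. Its regular classical points with irreducible Galois representation are dense. They transfer to $H$ by Theorem \ref{thm:rog}, so Lemma \ref{lem:glue} applies.
\end{proof}

\subsection{Locally analytic functions}
For $L/\Q_p$ finite, put $\Gamma_L=\Gal(L(\mu_{p^\infty})/L)$. Let $\nabla\in\Lie\Gamma_L$ be the element that acts by $1$ on $\Q_p(1)$.

Suppose that $U_\infty\subset X_\infty$ is the preimage of an affinoid $U\subset X_{J,L}$. Write $B=\OO(U_\infty)$, and let $B^{\mathrm{la}}$ be its locally analytic vectors for $J$. Let $\BB\subset B^{\mathrm{la}}$ be the ring of functions that are fixed by $G_{L(\mu_{p^\infty})}$ and locally analytic for $J\times\Gamma_L$.

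\begin{theorem}[Rodr\'iguez Camargo \cite{RC1,RC2}]\label{thm:sen}
The space $X_\infty$ has a basis of affinoid perfectoid opens $U_\infty$ with the following properties, for $J$ small and $L$ large.
\begin{enumerate}
\item\label{it:acyclic} For each locally analytic Banach representation $\mathcal{A}$ of $J\times\Gamma_L$,
\[R\Gamma(J\times\Gamma_L,\mathcal{A}\widehat\otimes\BB)\xrightarrow{\ \sim\ }R\Gamma_{\text{pro\'et}}(U,\mathcal{A}\widehat\otimes\widehat\OO).\]
\item\label{it:senrel} If $s\in\mathfrak{gl}_3\otimes\BB$ has image in $\EE(1)$, then $s+\tr(s)\nabla$ annihilates $\BB$. Those $s$ of trace zero annihilate $B^{\mathrm{la}}$.
\end{enumerate}
\end{theorem}

Part (1) combines the vanishing of the higher locally analytic vectors of $B$, the existence of an arithmetic Sen operator on $B^{\mathrm{la}}$, and the comparison theorems of \cite{RR}. Part (2) is the computation of the geometric and arithmetic Sen operators. Its sign can be checked on the image in $\OO^3$ of a finite-level generator of $\EE(1)$, where $\nabla$ acts by $1$ and $s$ acts by $-\tr(s)$.

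We need an identity theorem. Its proof uses the expansions of Berger--Colmez \cite{BC} and Pan \cite{Pa}.

\begin{lemma}\label{lem:identity}
A locally analytic section of $\LL_1$ on $X_\infty$ that vanishes on the open set $Z\cdot K(p^m)$, for some $m$, is zero.
\end{lemma}

\begin{proof}
Work first on a small $U_\infty$, where the section is a function $f\in B^{\mathrm{la}}$. Finite-level bases of $\EE(1)$ and $\omega_{\mathcal{G}^\vee}$ give an equivariant map from $U_\infty$ to the quotient of $\GL_3$ by the unipotent radical of $P$. Let $y_1,\dots,y_7$ be the pullbacks of local coordinates on this quotient. By Theorem \ref{thm:sen}\eqref{it:senrel}, $\mathfrak{gl}_3\otimes B^{\mathrm{la}}$ acts through commuting derivations $\partial_i$ with $\partial_iy_j=\delta_{ij}$.

In the analytic norm for a small subgroup, $\|\partial^{\mathbf{i}}f/\mathbf{i}!\|$ grows at most exponentially in $|\mathbf{i}|$. Choose finite-level functions $y_i'$ close to $y_i$. For $m'$ large, the series
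\[c_{\mathbf{i}}=\sum_{\mathbf{j}}\frac{(y'-y)^{\mathbf{j}}\,\partial^{\mathbf{i}+\mathbf{j}}f}{\mathbf{i}!\,\mathbf{j}!},\qquad f=\sum_{\mathbf{i}}c_{\mathbf{i}}\,(y-y')^{\mathbf{i}}\]
then converge in the $K(p^{m'})$-analytic norm. Each $c_{\mathbf{i}}$ is killed by the $\partial_i$, and so has level $K(p^{m'})$. If $f$ vanishes near a point, then so do all the $c_{\mathbf{i}}$. They therefore vanish on a whole connected component at level $K(p^{m'})$, and so does $f$.

Thus the support of the section is open and closed in $X_\infty$. By quasi-compactness, it is the preimage of a union of connected components at finite level. Each of these meets $Z$, so the support is empty.
\end{proof}

\section{Producing classical forms}\label{sec:produce}

\subsection{Ordinary cohomology}
Let $e$ be the ordinary projector of $U_{\diag(p,1,1)}$. Put
\[M=\Bigl(e\varinjlim_nH^2(X_{K_n,\overline{\Q}},\Q_p/\Z_p)\Bigr)^\vee,\qquad\HH=\Hom_{\mathrm{cont}}(M,\Q_p).\]
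Thus $\HH$ is the ordinary part of the completed $H^2$ of the tower $(X_{K_n})_n$. We recall the standard control results \cite{H1,TU}. The module $M$ is finitely generated over $\Z_p[[\Gamma]]$, and so is its analogue $M_1$ in degree one.

Let $F\subset\overline{\Q}_p$ be finite over $\Q_p$. Let $\kappa:\Gamma\to F^\times$ be a character that is algebraic on $1+p^n\Z_p$, and put $J=P_rK(p^n)$. Let $\mathcal{C}_\kappa$ be the continuous induction of $\kappa$ from $P_r$ to $J$. Let $\mathcal{A}_\kappa\subset\mathcal{C}_\kappa$ be the Banach space of functions that are analytic on $J/P_r\cong(p^n\Z_p)^2$.

Modulo any power of $p$, a high power of $\diag(p,1,1)$ contracts the unit balls of both spaces to the constants. So they have the same ordinary cohomology, which is finite-dimensional. Shapiro's lemma and the Hochschild--Serre sequence give a Hecke and Galois equivariant surjection
\begin{equation}\label{eq:control}
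eH^2(X_{J,\overline{\Q}},\mathcal{A}_\kappa)\longrightarrow(\HH\otimes\kappa)^\Gamma .
\end{equation}
Its kernel comes from the torsion of $M_1$, and vanishes for all but finitely many $\kappa$. If $\kappa$ has finite order, the source is the $\kappa^{-1}$-eigenspace of $eH^2(X_{K_n,\overline{\Q}},F)$.

Restriction to $\Ig_n$, followed by the edge map of the Hodge--Tate spectral sequence, sends $H^2(X_{K_n,C},\Z_p)$ to $H^0(\Ig_n,\Omega^2)(-2)$. Since $\Ig_n$ has a smooth formal model, a fixed multiple of this map is defined integrally and modulo every power of $p$ \cite[\S8]{BMS}. Passing to the limit gives a continuous Galois equivariant map
\[\ES:\HH\longrightarrow\VV(-2).\]
We extend it $C$-linearly, and use the same name for its composite with \eqref{eq:control}.

On finite-level classes, $\ES$ is Hecke equivariant. It is injective on their part of Hodge--Tate weight $2$, because that part is a space of classical $2$-forms \cite{DLLZ}.

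Suppose that $\kappa(t)=t$ on an open subgroup of $\Gamma$. Multiplying by $e_1$, we may then regard $\ES$ as a map
\begin{equation}\label{eq:target}
(\HH\otimes\kappa)^\Gamma\longrightarrow H^0(\Ig_n,\LL_1)(-1).
\end{equation}

\subsection{Extending sections from the Igusa tower}

\begin{proposition}\label{prop:extend}
Suppose that $\kappa(t)=t$ on an open subgroup of $\Gamma$. Let $L/F$ be finite, and let
\[c\in\bigl(eH^2(X_{J,\overline{\Q}},\mathcal{A}_\kappa)\otimes_FC(1)\bigr)^{G_L}.\]
Then $\ES(c)$ is the restriction to $Z$ of a classical form of weight two.
\end{proposition}

\begin{proof}
We shrink $J$ and enlarge $L$ as needed. Put $P'=P\cap J$. We may assume that $\kappa$ is the character by which $P'$ acts on $e_1$.

\emph{Step 1: a Lie algebra cocycle.} The ordinary part of $R\Gamma(X_{\overline{\Q}},\mathcal{A}_\kappa)$ is a direct summand with finite-dimensional cohomology. For a finite-dimensional $C$-representation of $G_L$, Galois cohomology vanishes in degrees at least two. By the Hochschild--Serre sequence, $c$ therefore lifts to $H^2(G_L,R\Gamma(X_{\overline{\Q}},\mathcal{A}_\kappa)\widehat\otimes_FC(1))$. We obtain a class
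\[\tilde c\in H^2_{\text{pro\'et}}\bigl(X^\circ_{J,L},\mathcal{A}_\kappa(1)\widehat\otimes_F\widehat\OO\bigr).\]
Restrict $\tilde c$ to an open $U$ as in Theorem \ref{thm:sen}, and use part \eqref{it:acyclic} of that theorem. Then restrict from $J$ to $P'$, apply the evaluation map $\mathcal{A}_\kappa\to\kappa$, and differentiate. The result is a class
\[[\Phi]\in H^2\bigl(\mathfrak{h},\,\kappa(1)\otimes\BB\bigr),\qquad \mathfrak{h}=\Lie P\oplus\Q_p\nabla ,\]
which is invariant under $P'\times\Gamma_L$.

\emph{Step 2: contraction.} Let $z=(z_1,z_2,z_3)^t\in\BB^3$ generate $\EE(1)$. Write $E_{ij}$ for the elementary matrices, and put
\[s_j=z_1E_{1j}+z_2E_{2j}+z_3E_{3j}+z_j\nabla\qquad(j=1,2,3).\]
By Theorem \ref{thm:sen}\eqref{it:senrel}, each $s_j$ annihilates $\BB$. The elements $s_2$ and $s_3$ lie in $\mathfrak{h}\otimes\BB$. Since $d\kappa(E_{ij})=0$ for $j\geq2$, they act on $\kappa(1)\otimes\BB$ as multiplication by $z_2$ and $z_3$. Their $\BB$-bilinear bracket is
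\[[s_2,s_3]=z_2s_3-z_3s_2 .\]
Extend cochains $\BB$-multilinearly. For any $1$-cochain $\Psi$ we get
\[(d\Psi)(s_2,s_3)=z_2\Psi(s_3)-z_3\Psi(s_2)-\Psi([s_2,s_3])=0 .\]
So $\Phi(s_2,s_3)$ depends only on $[\Phi]$.

The span of $s_2$ and $s_3$ is stable under $P'\times\Gamma_L$, and is isomorphic to $\Hom(\OO^3/e_1,\EE(1))$. Hence
\[g=\Phi(s_2,s_3)\otimes z^{-2}\otimes(e_2\wedge e_3)\]
is independent of $z$. It is an invariant section of $\kappa(1)\otimes\EE(1)^{-2}\otimes\det(\OO^3/e_1)$, and this bundle is $\LL_1$ by \eqref{eq:KS}. The construction commutes with shrinking $U$. The local sections therefore glue to a locally analytic section $g$ of $\LL_1$ on $X_\infty$ with $\mathfrak{h}g=0$.

\emph{Step 3: restriction to $Z$.} Let $D$ be a small polydisc in the Serre--Tate disc of an ordinary point, with Serre--Tate coordinates $q_2,q_3$. Extracting their $p$-power roots gives a torsor $\tilde D\to D$ under the unipotent radical of $P(\Z_p)$. A choice of bases of the multiplicative and \'etale parts of $T_p\mathcal{G}$ maps $\tilde D$ to $Z$.

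On $\tilde D$ we may take $z=e_1$. Then $s_j=E_{1j}$ for $j=2,3$, and these elements kill the restriction of $\BB$. So the pullback of $\tilde c$ is $\Phi(E_{12},E_{13})$ times the cup product of the Kummer classes of $q_2$ and $q_3$. The Hodge--Tate map sends this cup product to $d\log q_2\wedge d\log q_3$. By \cite{Ka}, the Kodaira--Spencer map identifies that form with $e_1^{-2}\otimes(e_2\wedge e_3)$. Sections on $Z$ are determined by their restrictions to the various $\tilde D$. Thus $g|_Z=\ES(c)$, up to a universal sign.

\emph{Step 4: $g$ has finite level.} Locally, write $g$ as a function $f\in\BB$ times a generator of $\LL_1$ defined at finite level over $L$. Then $\mathfrak{h}f=0$. Let $f'=Y_1\cdots Y_kf$, where $k\geq1$ and each $Y_i$ is $E_{21}$ or $E_{31}$. We have $\nabla f'=0$ and $E_{11}f'=-kf'$.

On $Z$ we have $z_2=z_3=0$, so the relation $s_1f'=0$ becomes $kz_1f'=0$. Thus $f'$ vanishes on $Z$. By the Poincar\'e--Birkhoff--Witt theorem, every derivative of $g$ of positive order vanishes on $Z$.

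Let $Y\in\mathfrak{gl}_3$. By Taylor's formula, $Yg$ vanishes on $Z\cdot K(p^m)$ for large $m$. Lemma \ref{lem:identity} gives $Yg=0$. So $g$ is fixed by an open subgroup, and it is classical by the Koecher principle.
\end{proof}

\section{Proof of Theorem \ref{thm:classical}}

We prove slightly more. The form attached to $x$ has the refinement at $\p$ determined by the $\psi_{i,x}$ through \eqref{eq:psi}. Moreover, if Set-up \ref{setup} holds and the line meets $\Omega$, the form can be chosen to have the refinement \eqref{eq:ref} at $w$.

Choose $r$ so that $\psi_1$ and $\psi_2\epsilon$ are trivial on $1+p^r\Z_p$ along the line. Let $\mathbf{T}$ be the abstract $\Z_p[[\Gamma]]$-algebra generated by the spherical Hecke operators of $G^1$ at unramified split places and by the $U_t$ at $\p$. When we prescribe \eqref{eq:ref}, we include the $U_t$ at $w$. We may replace $\JJ$ by a finite extension at any stage.

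\emph{The line occurs in $M$.} All but finitely many points of $\JJ$ of weight $(0,1,2)$ have irreducible Galois representation. By Theorem \ref{thm:rog}, they give eigenclasses in the groups $eH^2(X_{K_n})$, at a fixed tame level. Their eigenvalues are interpolated by a homomorphism $\vartheta:\mathbf{T}\to\JJ$ with
\begin{equation}\label{eq:theta}
\vartheta(t)=(\psi_3\epsilon^2)^{-1}(t)\qquad(t\in\Gamma).
\end{equation}
By \eqref{eq:control}, the support of $M\otimes_{\mathbf{T}}\JJ$ contains infinitely many points. Hence $\Hom_{\mathbf{T}}(M,\JJ)\neq0$.

Choose a non-zero $G_E$-stable submodule $\WW\subset\Hom_{\mathbf{T}}(M,\JJ)$ with absolutely irreducible generic fibre, on which the centre of $G(\A_f)$ acts by a character. As in Theorem \ref{thm:rog}, this character gives a Galois character $\eta$, unramified at $\p$.

For a point $x$ with field of values $F$, let $W_x\subset\HH\otimes F$ be the span of the maps $x\circ\phi$ with $\phi\in\WW$. For almost all $x$, this is the fibre of $\WW$ at $x$. At almost all points of weight $(0,1,2)$, its constituents are $\rho_x\otimes\eta_x$ by Theorem \ref{thm:rog}. Comparing traces, we find that $W_x\cong\rho_x\otimes\eta_x$ for almost all points $x$ of $\JJ$.

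\emph{The map $\ES$ is generically non-zero.} Put $\JJ^*=\Hom_{\mathrm{cont}}(\JJ,\Q_p)$. Each $\phi\in\WW$ gives a continuous map $\phi^*:\JJ^*\to\HH$. Let $\Sigma$ be an infinite set of closed points of $\Spec\JJ[1/p]$. No non-zero element of $\JJ$ vanishes on $\Sigma$. By Schikhof duality \cite{ST}, the functionals that factor through a point of $\Sigma$ span a dense subspace of $\JJ^*$. We use this twice.

First, take for $\Sigma$ almost all points of weight $(0,1,2)$. It follows that $\ES$ is $\mathbf{T}$-equivariant on the image of $\phi^*$. At such a point $W_x$ has the Hodge--Tate weight $2$, so $\ES(W_x)\neq0$. Hence $\ES\circ\phi^*\neq0$ for some $\phi$.

Second, it now follows that there are only finitely many closed points such that $\ES(W_x)=0$ for every $x$ above them. So we may restrict attention to points $x$ as in the theorem with $\ES(W_x)\neq0$.

\emph{Conclusion.} Let $x$ be such a point. By \eqref{eq:theta}, we have $W_x\subset(\HH\otimes\kappa)^\Gamma$, where $\kappa(t)=t$ on an open subgroup. Discarding finitely many $x$, we may assume that \eqref{eq:control} is an isomorphism.

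The representation $W_x|_{G_\p}$ is Hodge--Tate with weights $0$ and $1$. By Tate's theorem, the target of \eqref{eq:target} has no Galois invariants, so $\ES$ kills the part of weight $0$. Thus, for large $L$, there is $c\in(W_x\otimes_FC(1))^{G_L}$ with $\ES(c)\neq0$.

By Proposition \ref{prop:extend}, $\ES(c)$ is the restriction of a classical form $g$ of weight two. Restriction to $Z$ is injective and equivariant, so $g$ is an eigenform with the eigenvalues prescribed by $x$. By \eqref{eq:norm}, its refinement at $\p$ is the stated one. Finally, $g$ is cuspidal, because eigensystems occurring on the boundary have reducible Galois representations. \qed

\section{Proof of Theorem \ref{thm:finite}}

We identify $E_w$ with $\Q_\ell$, and extend this to an isomorphism $\C\cong\overline{\Q}_\ell$. The coefficient representation of weight $(0,1,k+2)$ is a $k$-th symmetric power, and is defined over $E$. Shrink $K$ so that it is neat away from $\ell$. Choose $r\geq2$ so that the characters in any refinement at $w$ of a representation of level $K$ are trivial on $\Delta:=1+\ell^r\Z_\ell$. Put $\Delta_n=1+\ell^n\Z_\ell$.

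Let $\zeta$ be a character of $\Delta/\Delta_n$. Consider the complex automorphic forms on $H$ of weight $(0,1,k+2)$ and level $K$ away from $\ell$ that satisfy the following condition at $w$. The matrices that are upper triangular modulo $\ell^n$, with diagonal entries in $\Delta$, act through $\zeta$ of the third diagonal entry. Let $S(k,\zeta)$ be the subspace on which
\[U_{\diag(\ell,1,1)}^N-\theta_1\qquad\text{and}\qquad U_{\diag(\ell,\ell,1)}^N-\theta_1\theta_2\]
are nilpotent. By \eqref{eq:U}, each $\pi$ as in the theorem contributes to $S(m-2,1)$. Since $\theta_i\in E$, we have
\begin{equation}\label{eq:conj}
\sigma S(k,\zeta)=S(k,\sigma\circ\zeta)\qquad\text{for all }\sigma\in\mathrm{Aut}(\C/E).
\end{equation}

In these weights the two operators need no normalizing factor. So $S(k,\zeta)$ is ordinary at $w$, and is independent of $n$. Hida theory gives a finite free $\Z_\ell[[\Delta]]$-module $\mathcal{S}$, whose fibre at the character $z\mapsto z^k\zeta(z)$ is dual to the ordinary forms of weight $(0,1,k+2)$ and character $\zeta$. See \cite[\S2]{Ge}. The proof there applies also to $\ell=2$, since $\Delta$ is torsion-free. A change of conventions only replaces $\zeta$ by $\zeta^{-1}$, which does not affect what follows.

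Over the fraction field, the common generalized kernel of the two displayed operators is a direct summand of $\mathcal{S}$. This decomposition specializes correctly outside a finite set of characters. So there is an integer $k_0$ with the following property. For each Hecke operator $T$ away from $\ell$, the trace of $T$ on this summand is a measure $\mu_T\in\Z_\ell[[\Delta]]$ with
\begin{equation}\label{eq:moments}
\int_\Delta z^k\zeta(z)\,d\mu_T=\tr\bigl(T\mid S(k,\zeta)\bigr)\qquad\text{for all }k\geq k_0\text{ and all }\zeta .
\end{equation}

Let $\q$ be a prime of $E$ above a split prime $q\nmid p\ell$ at which $K$ is maximal. Let $T$ be the double coset of $\diag(q,1,1)$ at $\q$. Its adjoint $T^*$ is the double coset of the inverse.

\begin{lemma}\label{lem:measure}
The measure $\mu_T$ has finite support. Each $s$ in the support lies in $E$ and satisfies $s\bar s=1$ and $qs\in\OO_E$.
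\end{lemma}

\begin{proof}
Fix $k\geq k_0$. For $\gamma\in\Delta/\Delta_n$, let $m(\gamma)$ and $m^*(\gamma)$ be the masses of $\gamma\Delta_n$ under $z^k\mu_T$ and $z^k\mu_{T^*}$. By \eqref{eq:moments},
\[m(\gamma)=\frac{1}{[\Delta:\Delta_n]}\sum_\zeta\zeta(\gamma)^{-1}\tr\bigl(T\mid S(k,\zeta)\bigr).\]
By \eqref{eq:conj}, $m(\gamma)\in E$. By adjointness,
\begin{equation}\label{eq:adj}
\overline{m(\gamma)}=m^*(\gamma^{-1}).
\end{equation}
The operator $q^kT$ preserves the integral automorphic forms at every place not dividing $\ell$. Hence $q^km(\gamma)$ is integral away from $\ell$. It is integral at $w$ because $\mu_T$ is $\Z_\ell$-valued. It is integral at $\bar w$ by \eqref{eq:adj}, because $\mu_{T^*}$ is $\Z_\ell$-valued. So $q^km(\gamma)\in\OO_E$, and every non-zero mass has $|m(\gamma)|\geq q^{-k}$.

On the other hand, the traces in \eqref{eq:moments} are bounded by $D=(q^2+q+1)\,\mathrm{rank}\,\mathcal{S}$. Parseval's identity gives
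\[\sum_{\gamma\in\Delta/\Delta_n}|m(\gamma)|^2\leq D^2 .\]
At most $D^2q^{2k}$ cosets have non-zero mass, whatever $n$ is. Therefore $\mu_T=\sum_sn_s[s]$ is a finite sum with all $n_s\neq0$.

We have shown that $n_s(qs)^k\in\OO_E$ for every $k\geq k_0$. This forces $s\in E$ and $qs\in\OO_E$. By \eqref{eq:adj}, $\mu_{T^*}=\sum_sn_s^*[s^{-1}]$ with $\overline{n_ss^k}=n_s^*s^{-k}$. Comparing $k$ and $k+1$ gives $\bar s=s^{-1}$.
\end{proof}

Since $qs$ is an integer of norm $q^2$, the ideal $(s)$ is $(1)$, $\q/\bar\q$ or $\bar\q/\q$. Let $\lambda$ be the algebraic Hecke character with $\lambda(\mathfrak{a})=(\delta/\bar\delta)^{12}$ when $\mathfrak{a}^h=(\delta)$. Put $d=12h$. Then
\[s^d\in\{1,\lambda(\q),\lambda(\q)^{-1}\}.\]

Let $R_k$ be the direct sum of the $p$-adic representations $r_\pi$, taken with the multiplicities with which the $\pi$ contribute to $S(k,1)$. For $k\geq k_0$ we have $\tr R_k(\Frob_\q)=\sum_sn_ss^k$. The primes $\q$ have density one in $E$. By the Chebotarev density theorem, we obtain the relation
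\[[R_{k+3d}]-[R_k]=\bigl(1+[\lambda]+[\lambda^{-1}]\bigr)\bigl([R_{k+2d}]-[R_{k+d}]\bigr)\qquad(k\geq k_0)\]
in the Grothendieck ring of $p$-adic representations of $G_E$.

By induction, each irreducible constituent of each $R_k$ is a twist, by a power of $\lambda$, of a constituent of some $R_j$ with $j<k_0+3d$. So the differences of its Hodge--Tate weights are bounded independently of $k$. An irreducible $r_\pi$ of weight $(0,1,m)$ can therefore occur only for bounded $m$. \qed

\section{Proof of Theorem \ref{thm:main}}

Since $\rho$ is semisimple, \ref{it:end} implies \ref{it:dec}.

\subsection{The two local conditions are equivalent}
Assume \ref{it:dec}. Write $\rho|_{G_\p}=\chi\oplus\sigma$, where $\sigma$ is an extension of $\psi_j$ by $\psi_i$. Consider the points of $\Omega$ where $\psi_i$ has weight $0$, $\psi_j$ has weight $1$, and $\chi$ has a given weight in $\{0,1\}$. They are Zariski dense. They are de Rham, because every extension of such characters is. This gives \ref{it:dR}.

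Assume \ref{it:dR}. If $\theta\neq1$ is a de Rham character of weight at least $0$, then $H^1_g(\Q_p,\theta)=0$. So at a de Rham point of $\Omega$ with weights $\{0,0,1\}$, the two characters of weight $0$ are subrepresentations. At one with weights $\{0,1,1\}$, the two characters of weight $1$ are quotients. By the choice of $\Omega$, two of the $\psi_i$ are subrepresentations of $\rho|_{G_\p}$ and two are quotients. One of the three is then both, and is a direct summand. This gives \ref{it:dec}.

It remains to show that \ref{it:dec} implies \ref{it:end}. From now on, suppose that $\rho$ is irreducible and that $\chi\in\{\psi_1,\psi_2,\psi_3\}$ is a direct summand of $\rho|_{G_\p}$. Let $\psi,\psi'$ be the other two characters, in their given order. We will reach a contradiction.

\subsection{Companion families}

\begin{proposition}\label{prop:companion}
Both $(\rho;\psi,\psi',\chi)$ and $(\rho;\chi,\psi,\psi')$ are Hida families.
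\end{proposition}

\begin{proof}
By the duality \eqref{eq:dual}, it suffices to prove the following: if $\chi$ is $\psi_2$ or $\psi_3$, then $(\rho;\psi_1,\psi_3,\psi_2)$ is a Hida family.

Let $x\in\Omega$ have weight $(0,1,1)$. The complement of $\chi_x$ has the distinct Sen weights $0$ and $1$, so $\rho_x|_{G_\p}$ is Hodge--Tate. Apply Theorem \ref{thm:classical} to every line that meets $\Omega$. We get a Zariski dense set of such $x$ that come from cusp forms of weight two and fixed tame level.

Let $(\beta_1,\beta_2,\beta_3)$ be the ordinary refinement of one of these forms. The $\beta_i$ are distinct on $\Z_p^\times$, so the component at $\p$ is an irreducible principal series. Hence $(\beta_1,\beta_3,\beta_2)$ is also a refinement. It is ordinary because $h_2=h_3$. By Theorem \ref{thm:hida}\eqref{it:family}, the system $(\rho_x;\psi_{1,x},\psi_{3,x},\psi_{2,x})$ is a point of a fixed algebra $\TT(K^p)$. Now apply Lemma \ref{lem:glue}.
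\end{proof}

\subsection{The Frobenius eigenvalue at $w$}
Let $\varpi\in\OO_E$ generate $\bar w^h$.

\begin{proposition}\label{prop:kronecker}
Let $x\in\Omega$. Suppose that a Picard cusp form of weight two has at $w$ the refinement obtained from \eqref{eq:ref} by specializing at $x$. Then the monodromy of $\rho$ at $w$ has rank one, and $x(a)^h/\varpi$ is a root of unity.
\end{proposition}

\begin{proof}
We write $a,b$ for $x(a),x(b)$. Let $\val$ be any valuation of $\overline{\Q}$ above $w$ with $\val(\ell)=1$. Theorem \ref{thm:hida}\eqref{it:slopes} gives $\val(a)\geq0$ and $\val(a^2b\ell)=2$. In rank two we would have $b=a\ell^2$, which is impossible. So the rank is one.

By \eqref{eq:unlinked}, the principal series with these characters has exactly two constituents. The one with refinement \eqref{eq:ref} is induced from a twisted Steinberg representation of $\GL_2$. It also has the refinement $(\beta,\alpha,\alpha|\cdot|^{-1})$. Applying Theorem \ref{thm:hida}\eqref{it:slopes} to the latter gives $\val(a\ell)\leq1$. Hence $\val(a)=0$ at every place above $w$.

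The component at $w$ is unitary, so the set $\{a/\ell,\,a,\,b/\ell\}$ is stable under $z\mapsto1/\bar z$. Its first two elements cannot both be fixed. If one of them were fixed and the other exchanged with $b/\ell$, we would have $b/a\in\{\ell^{-1},\ell^2\}$, contrary to \eqref{eq:unlinked}. So they are exchanged with each other, and $a\bar a=\ell$.

The same reasoning applies to every conjugate of the form under $\mathrm{Aut}(\C/E)$. So all conjugates of $a$ have absolute value $\ell^{1/2}$. From $a\bar a=\ell$ we also get $\val(a)=1$ at every place above $\bar w$.

For a prime $q\neq\ell$, Hecke operators at $w$ do not increase the $q$-adic supremum norm of a form on the locus of good reduction. Hence $a$ and $\bar a=\ell/a$ are integral away from $\ell$. We conclude that $a^h/\varpi$ is an algebraic unit whose conjugates all have absolute value one. By Kronecker's theorem, it is a root of unity.
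\end{proof}

Choose a line $\Spec\JJ$ of the family $(\rho;\psi,\psi',\chi)$ that meets $\Omega$. All but finitely many of its points lie in $\Omega$. Put $u=a^h/\varpi\in\JJ^\times$.

\begin{proposition}\label{prop:constant}
The element $u$ is a root of unity.
\end{proposition}

\begin{proof}
At the points of $\JJ$ in $\Omega$ where $\chi$ has weight $1$, the local representation is Hodge--Tate. Apply Theorem \ref{thm:classical}, with the refinement \eqref{eq:ref} prescribed, and then Proposition \ref{prop:kronecker}. We find that $x(u)$ is a root of unity at infinitely many of these points.

Next consider the dual of the family $(\rho;\chi,\psi,\psi')$. Where $\chi$ has weight $m$ on $\Spec\JJ$, this dual family has weight $(0,1,1-m)$. So $\Spec\JJ$ is one of its lines. Its parameter at $w$ is $a^\dagger=\ell\,\xi(\Frob_w)/a$. Up to roots of unity, we have $\xi(\Frob_w)^h=\varpi/\bar\varpi$, and therefore $(a^\dagger)^h/\varpi=u^{-1}$. The argument of the first paragraph now shows that $x(u)$ is a root of unity at infinitely many points where $\chi$ has weight $0$.

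Replace $u$ by a power that is congruent to $1$ modulo the maximal ideal of $\JJ$. Put $\tau=\chi(1+p)\in\JJ^\times$. Where $\chi$ has weight $m$, the value of $\tau$ is $(1+p)^{-m}$ times a root of unity. As $\JJ$ is finite over $\Z_p[[\tau-1]]$, some non-zero power series over $\Z_p$ vanishes at $(\tau-1,u-1)$.

By Monsky's theorem \cite{Mo}, the pairs of $p$-power roots of unity at which such a series vanishes lie in finitely many sets of the form $\{X^iY^j=1\}$, with $(i,j)\in\Z_p^2\setminus\{0\}$. Apply this to the points of weight $0$. One relation $\tau^iu^j=1$ holds at infinitely many of them, and hence holds in $\JJ$.

Evaluate this relation at a point of weight $1$ where $u$ is a root of unity. It shows that $(1+p)^i$ is a root of unity, so $i=0$. Thus $u^j=1$ with $j\neq0$.
\end{proof}

\subsection{End of the proof}
By Proposition \ref{prop:constant}, we have $a^{hn}=\varpi^n$ in $\JJ$ for some $n\geq1$. For each $m\geq2$, choose a point of $\JJ$ at which $\chi\epsilon^m$ is trivial on $1+p\Z_p$. It is a regular point of $(\rho;\psi,\psi',\chi)$. So it comes from an automorphic representation $\pi_m$ of $H$ of weight $(0,1,m)$, whose level is bounded independently of $m$.

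For almost all $m$, the point lies in $\Omega$. Then $r_{\pi_m}$ is irreducible, and $\pi_m$ has a refinement at $w$ with $\beta_1(\ell)=\beta_2(\ell)/\ell=a$. Since $\varpi$ is a unit at $w$, this contradicts Theorem \ref{thm:finite}, applied with $N=hn$ and $\theta_1=\theta_2=\varpi^n$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The representations in question lie on finitely many Hida families. These families are non-endoscopic and satisfy Set-up \ref{setup}. By Theorem \ref{thm:main} and Section \ref{sec:omega}, their points in $\Omega$ are indecomposable at $\p$. So the weights of the decomposable points are zeros of a fixed non-zero element of $\Lambda$.

Level $K$ allows only finitely many finite-order parts for the $\psi_i$ on inertia. For each of them, this element becomes a non-zero analytic function of $(h_1,h_2,h_3)\in\Z_p^3$. Its zero set is closed and has measure zero, so it meets $\Z^3$ in a set of density zero.
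\end{proof}

\section{Limitations of the method}\label{sec:limits}

We expect Theorem \ref{thm:main} to hold without Set-up \ref{setup}, but we have not proved this. Monodromy at $w$ is what fixes a slope at every $\ell$-adic place at once. Theorems \ref{thm:classical} and \ref{thm:finite}, Proposition \ref{prop:companion}, and the equivalence of \ref{it:dR} and \ref{it:dec} do not use it.

Condition \ref{it:dR} involves two singular weights, and the proof uses both. With only one, the argument of Proposition \ref{prop:constant} gives a relation $\tau^iu^j=1$, but no way to show that $i=0$.

The same difficulty arises for the Yoshida families of \cite{DP}. There the two local summands have equal rank, so there is essentially only one smallest singular weight, namely $(2,2)$. Moreover, a constant parameter for the two Steinberg blocks at $\ell$ would not make the forms of large weight ordinary at $\ell$. Our method therefore does not give an unconditional characterization of Yoshida families.

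\begin{thebibliography}{CWE2}

\bibitem[BC]{BC} L. Berger and P. Colmez, \emph{Th\'eorie de Sen et vecteurs localement analytiques}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[BPS]{BPS} S. Bijakowski, V. Pilloni and B. Stroh, \emph{Classicit\'e de formes modulaires surconvergentes}, Ann. of Math. \textbf{183} (2016).

\bibitem[BR]{BR} D. Blasius and J. Rogawski, \emph{Tate classes and arithmetic quotients of the two-ball}, in \cite{LR}.

\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem[Bu]{Bu} K. Buzzard, \emph{Analytic continuation of overconvergent eigenforms}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

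\bibitem[CWE1]{CWE1} F. Castella and C. Wang-Erickson, \emph{Class groups and local indecomposability for non-CM forms}, with an appendix by H. Hida, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[CWE2]{CWE2} F. Castella and C. Wang-Erickson, \emph{Critical $\Lambda$-adic modular forms and bi-ordinary complexes}, arXiv:2406.08460.

\bibitem[DP]{DP} S. V. Deo and B. Palvannan, \emph{On local characterizations of Hida families of Siegel modular forms}, arXiv:2602.20737.

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Ge]{Ge} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. \textbf{373} (2019).

\bibitem[GV]{GV} E. Ghate and V. Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic representations}, Ann. Inst. Fourier \textbf{54} (2004).

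\bibitem[H1]{H1} H. Hida, \emph{Control theorems of $p$-nearly ordinary cohomology groups for $\mathrm{SL}(n)$}, Bull. Soc. Math. France \textbf{123} (1995).

\bibitem[H2]{H2} H. Hida, \emph{Control theorems of coherent sheaves on Shimura varieties of PEL type}, J. Inst. Math. Jussieu \textbf{1} (2002).

\bibitem[H3]{H3} H. Hida, \emph{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Hs]{Hs} M.-L. Hsieh, \emph{Eisenstein congruence on unitary groups and Iwasawa main conjectures for CM fields}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Ka]{Ka} N. Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981.

\bibitem[LR]{LR} R. Langlands and D. Ramakrishnan (eds.), \emph{The zeta functions of Picard modular surfaces}, CRM, Montr\'eal, 1992.

\bibitem[Mo]{Mo} P. Monsky, \emph{On $p$-adic power series}, Math. Ann. \textbf{255} (1981).

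\bibitem[Pa]{Pa} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[RR]{RR} J. Rodrigues Jacinto and J. E. Rodr\'iguez Camargo, \emph{Solid locally analytic representations of $p$-adic Lie groups}, Represent. Theory \textbf{26} (2022).

\bibitem[RC1]{RC1} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, arXiv:2205.02016.

\bibitem[RC2]{RC2} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[Ro]{Ro} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies \textbf{123}, Princeton, 1990.

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Banach space representations and Iwasawa theory}, Israel J. Math. \textbf{127} (2002).

\bibitem[St]{St} E. Stubley, \emph{Classical forms of weight one in ordinary families}, J. Th\'eor. Nombres Bordeaux \textbf{35} (2023).

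\bibitem[TU]{TU} J. Tilouine and E. Urban, \emph{Several-variable $p$-adic families of Siegel--Hilbert cusp eigensystems and their Galois representations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{32} (1999).

\end{thebibliography}

\end{document}
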